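\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[text={6.3in,8.6in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Nonuniqueness of distributional solutions]{Nonuniqueness of distributional solutions\\ to porous medium and fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension and for every positive $m\neq1$, the equation $u_t=\Delta(|u|^{m-1}u)$ has nontrivial distributional solutions that are compactly supported in space and time, and continuous in time with values in $L^r$ for some $r>\max\{1,m\}$. Every integrable datum has uncountably many solutions in $C([0,\infty);L^1)$. Hence the extra hypotheses in the uniqueness theorems of Brezis--Crandall and Herrero--Pierre, and the sign condition in the continuity theorem of Dahlberg--Kenig, cannot be removed. If $\phi$ is odd, increasing, concave and $C^1$ on $(0,\infty)$, and not regularly varying of index one, we show that distributional solutions to $u_t=\Delta\phi(u)$ on a manifold are unique if and only if the manifold is stochastically complete and $\phi$ is bounded.
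\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a connected, noncompact Riemannian manifold of dimension $N\ge1$, the main example being $\R^N$. The function $\phi:\R\to\R$ is continuous, odd and strictly increasing, and $T\in(0,+\infty]$. We study the Cauchy problem
\begin{equation}\label{cp}
\begin{cases}
u_t=\Delta\phi(u) & \text{in } M\times(0,T),\\
u(\cdot,0)=u_0 & \text{in } M.
\end{cases}
\end{equation}
The equation makes sense in distributions as soon as $u$ and $\phi(u)$ are locally integrable. The choice
\begin{equation}\label{power}
\phi(s)=|s|^{m-1}s
\end{equation}
gives the \emph{porous medium equation} for $m>1$ and the \emph{fast diffusion equation} for $0<m<1$, see \cite{DaK,V}.

For $m=1$ all distributional solutions are smooth, and nonuniqueness can only come from infinity. For $m\ne1$, three classical theorems on $\R^N$ point in the same direction:
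\begin{itemize}
\item two \emph{bounded} solutions in $C([0,T);L^1)$ with the same datum coincide (Brezis and Crandall \cite{BC});
\item if $m<1$, two solutions in $C([0,T);L^1_{\rm loc})$ with the same datum coincide provided they are \emph{strong}, that is $u_t\in L^1_{\rm loc}$ (Herrero and Pierre \cite{HP});
\item if $m>1$, every \emph{nonnegative} distributional solution is continuous (Dahlberg and Kenig \cite{DK}).
\end{itemize}
Each of them has a hypothesis that is not needed to give a meaning to the equation. The same is true of the other standard results. The duality method asks that $u,\phi(u)\in L^2$ and the monotonicity method that $u\in L^{1+m}$, see \cite{V} and the survey \cite{BF}. Grillo, Muratori and Punzo \cite{GMP} removed the assumption on $u_t$ from \cite{HP}, but for nonnegative solutions in an $L^2_{\rm loc}$ setting. As far as we know, it has remained open whether a distributional solution in $C([0,T);L^1)$ is determined by its initial datum. We show that it is not.

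Our uniqueness results build on the work of Grillo, Ishige and Muratori \cite{GIM}. For concave $\phi$, they proved that nonnegative bounded solutions are unique exactly when $M$ is stochastically complete; see \cite{GIMP} for general $\phi$. Their idea is to detect nonuniqueness through a time integral of $\phi(u_1)-\phi(u_2)$, which concavity and Jensen's inequality turn into a subsolution of a semilinear elliptic equation. That argument extends to solutions of any sign with $u\phi(u)\in L^1_{\rm loc}$. For nonuniqueness, note that $W=\int_0^t(\phi(u)-\phi(\bar u))\,ds$ describes a solution $u$ with the same datum as $\bar u$ precisely when
\begin{equation}\label{incl}
\big(\bar u+\Delta W,\ \phi(\bar u)+W_t\big)\ \text{ lies on the graph of }\phi .
\end{equation}
At lower integrability, we show that any small test function can be corrected to an exact solution of \eqref{incl}. The correction requires a further tool, convex integration, whose sources are given in Remark \ref{credit}.

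\subsection{Statement of the main results}

Solutions are meant in the sense of Definition \ref{ds}. A \emph{cylinder} is a set $Q=B\times(t_1,t_2)$, where $0<t_1<t_2<T$ and $B$ is a coordinate ball compactly contained in a chart. Our only structural assumption is that $\phi$ is not regularly varying of index one:
\begin{equation}\label{nl}
\text{for some } L>1,\quad \frac{\phi(Ls)}{\phi(s)}\ \text{ does not tend to } L \text{ as } s\to+\infty .
\end{equation}

\begin{thm}\label{gen}
Let $\phi$ be unbounded and satisfy \eqref{nl}, and let $Q$ be a cylinder. Then \eqref{cp} with $u_0=0$ has a nontrivial solution $u$, supported in $\overline Q$, such that $u,\phi(u)\in C([0,T);L^1(M))$.
\end{thm}

For powers we can say more. Set
\[
r_*(m):=\sup_{\lambda>0}\left(\frac1{1+\lambda}+\frac{m\lambda^m}{1+\lambda^m}\right).
\]
Taking $\lambda$ small if $m<1$ and large if $m>1$, one sees that $\max\{1,m\}<r_*(m)<1+m$ for $m\neq1$.

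\begin{thm}\label{pow}
Let $\phi$ be given by \eqref{power} with $m>0$, $m\ne1$, and let $\max\{1,m\}\le r<r_*(m)$. Let $Q=B\times(t_1,t_2)$ be a cylinder and $\bar u$ a solution to \eqref{cp} that belongs to $C([t_1,t_2];L^r(B))$. Then for every $\delta>0$ there are uncountably many solutions $u$ with the same datum such that:
\begin{enumerate}[(i)]
\item $u-\bar u$ is supported in $\overline Q$, belongs to $C([0,T);L^r(M))$, and $\sup_t\|u(t)-\bar u(t)\|_r<\delta$;
\item neither $u_+$ nor $u_-$ belongs to $L^s(Q')$, for any $s>r$ and any nonempty open set $Q'\subset Q$.
\end{enumerate}
\end{thm}

By (ii), the Dahlberg--Kenig theorem fails for solutions that change sign. The other two theorems fail without their extra hypotheses, and do so for every datum.

\begin{cor}\label{all}
Let $M=\R^N$, $T=+\infty$ and $\phi$ be given by \eqref{power} with $m>0$, $m\neq1$. Every $u_0\in L^1(\R^N)$ has uncountably many solutions in $C([0,\infty);L^1(\R^N))$. If $m<1$, the same holds with $L^1_{\rm loc}$ in place of $L^1$.
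\end{cor}

We turn to uniqueness. Following \cite{GIM}, write $\phi\in\mathfrak C$ if $\phi$ is in addition concave and $C^1$ on $(0,+\infty)$.

\begin{thm}\label{char}
Let $N\ge2$ and let $\phi\in\mathfrak C$ satisfy \eqref{nl}. Then the following are equivalent:
\begin{enumerate}[(a)]
\item $M$ is stochastically complete and $\phi$ is bounded.
\item For every $u_0\in L^1_{\rm loc}(M)$, problem \eqref{cp} has at most one solution.
\item For $u_0=0$, problem \eqref{cp} has only the trivial solution.
\end{enumerate}
\end{thm}

\begin{thm}\label{uni}
Let $M=\R^N$ and $\phi$ be given by \eqref{power} with $0<m<1$. For every $u_0\in L^1_{\rm loc}(\R^N)$, problem \eqref{cp} has at most one solution in $L^{1+m}_{\rm loc}(\R^N\times(0,T))$.
\end{thm}

\begin{oss}\label{credit}\rm
The measures of Definition \ref{stair} are staircase laminates. These were introduced by Faraco \cite{F}, and used with convex integration and Baire category by Astala, Faraco and Sz\'ekelyhidi \cite{AFS}; see also \cite{KMSX}. The closest earlier work is the construction by Colombo and Tione \cite{CT} of very weak $p$-harmonic functions of infinite energy. The exponent $r_*(m)$ is the one given by their staircase for $p=m+1$. What we add is a realization of such measures by the pair $(\Delta W,W_t)$ on \emph{every} time slice, which yields continuity in time, and a lacunary staircase that needs only \eqref{nl}. Irregular solutions were known for parabolic systems \cite{MRS} and for linear equations with discontinuous coefficients \cite{PS}. The use of $\int_0^t\phi(u)\,ds$ in uniqueness proofs goes back to Oleinik, see \cite{V}.
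\end{oss}

\begin{oss}\rm
Degeneracy plays no role. Theorem \ref{gen} applies to $\phi(s)=s+\eps s\sin\log(1+s^2)$ for small $\eps>0$, which is smooth and satisfies $|\phi'-1|\le3\eps$. On the other hand, we do not determine the exact integrability threshold for powers: the range $r_*(m)\le r<1+m$ is left open.
\end{oss}

Section \ref{model} illustrates the construction for $m=1/2$. Section \ref{prel} defines solutions and states two tools, and Section \ref{proofs} contains the proofs of the results above. The two tools are proved in Appendices \ref{appA} and \ref{appB}.

\section{A model fast diffusion case}\label{model}

This section is only a guide to the proofs. Take $m=1/2$ and $\bar u=0$. For any test function $W$, the pair $(u,v)=(\Delta W,W_t)$ solves $u_t=\Delta v$. We want to remove its \emph{defect} $u-\phi^{-1}(v)$. A small perturbation of $W$ that oscillates fast in space changes $u$ and hardly affects $v$. One that oscillates fast in time does the opposite. So we may split either coordinate into two values, as long as its mean is kept.

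Start from the state $(d,0)$, whose defect is $d>0$, and let $b$ be large. Splitting the first coordinate gives $(4b,0)$ on a fraction $d/(4b)$ of the domain, and the point $(0,0)$ of the graph elsewhere. Now split $(4b,0)$ into $(4b,2\sqrt b)$ and $(4b,-\sqrt b)$, in proportions $1/3$ and $2/3$. The first state lies on the graph and the second has defect $5b$. The mean defect has become
\[
\frac d{4b}\cdot\frac23\cdot5b=\frac56\,d ,
\]
while the mean displacement is $O(d)$. Repeating the operation therefore gives a sequence that converges geometrically in $L^1$. For linear $\phi$ the same computation gives the factor $1$.

\section{On solutions and their potentials}\label{prel}

\begin{den}\label{ds}
Let $u_0\in L^1_{\rm loc}(M)$. A solution to \eqref{cp} is a function $u$ such that $u,\phi(u)\in L^1_{\rm loc}(M\times[0,T))$, $u_t=\Delta\phi(u)$ in $\mathcal D'(M\times(0,T))$, and $u(t)\to u_0$ in $L^1_{\rm loc}(M)$ as $t\to0$ outside a null set of times.
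\end{den}

Fix a cylinder $Q=B\times(t_1,t_2)$. We write $y=(x,t)$, denote by $dx$ the Riemannian measure, and set
\[
DW:=(\Delta W,W_t).
\]
Every pair $(u,v)=DW$ satisfies $u_t=\Delta v$. When $\phi$ is unbounded, we write points of $\R^2$ as
\[
[\xi,\zeta]:=(\xi,\phi(\zeta)),
\]
so that the graph of $\phi$ is $\{\xi=\zeta\}$.

\begin{den}\label{stair}
Let $\phi$ be unbounded, $z=[u,w]\in C(\overline Q;\R^2)$, and let $a_j,b_j\in C(\overline Q)$ satisfy
\[
\max\{|u|,|w|\}<a_1<\dots<a_n,\qquad \max\{|u|,|w|\}<b_1<\dots<b_n .
\]
At a point $y$ where $u\ge w$, put $a_0=u$, $b_0=-w$, $p_0=1$ and
\[
q_j=p_{j-1}\,\frac{a_{j-1}+b_{j-1}}{a_j+b_{j-1}},\qquad
p_j=q_j\,\frac{\phi(a_j)+\phi(b_{j-1})}{\phi(a_j)+\phi(b_j)}\qquad(1\le j\le n).
\]
The staircase at $y$ is the probability measure
\begin{equation}\label{nu}
\nu_y=p_n\,\delta_{[a_n,-b_n]}+\sum_{j=1}^n\Big((p_{j-1}-q_j)\,\delta_{[-b_{j-1},-b_{j-1}]}+(q_j-p_j)\,\delta_{[a_j,a_j]}\Big).
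\end{equation}
Where $u<w$, we let $\nu_y$ be the reflection through the origin of the staircase associated with $-z(y)$.
\end{den}

All atoms in \eqref{nu} except the first lie on the graph, and $\nu_y=\delta_{z(y)}$ where $u=w$. Our first tool says that a staircase can be imitated by a potential, at all times simultaneously.

\begin{pro}\label{real}
In the setting of Definition \ref{stair}, assume that $u-w$ has compact support in $Q$. For every continuous $G:\overline Q\times\R^2\to\R^2$ and every $\eps>0$ there is $W\in C_c^\infty(Q)$ such that $|W|\le\eps$ and
\[
\left|\int_BG(y,z+DW)\,dx-\int_B\int_{\R^2}G(y,Z)\,d\nu_y(Z)\,dx\right|\le\eps\qquad\forall t\in[t_1,t_2].
\]
The same holds with $DW$ replaced by $\widetilde DW:=(W_t,\Delta W)$.
\end{pro}

The second tool takes the place of the ordering of solutions used in \cite{GIM}.

\begin{pro}\label{kato}
Let $\phi\in\mathfrak C$, and let $u_1,u_2$ be solutions with $u_i\,\phi(u_i)\in L^1_{\rm loc}(M\times(0,T))$. Then
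\begin{equation}\label{K}
\partial_t|u_1-u_2|\le\Delta|\phi(u_1)-\phi(u_2)|\qquad\text{in }\mathcal D'(M\times(0,T)).
\end{equation}
\end{pro}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{gen}]
By \eqref{nl} there is a sequence $s_k\to\infty$ along which the ratio of the slopes $\phi(s_k)/s_k$ and $\phi(Ls_k)/(Ls_k)$ stays away from $1$. Call these slopes $\mu_k^-<\mu_k^+$. The number
\[
\mu_k:=\frac{\phi(s_k)+\phi(Ls_k)}{s_k+Ls_k}
\]
is a convex combination of them, with both weights at least $1/(1+L)$. Hence $\mu_k^-\le\vartheta\mu_k$ and $\mu_k\le\vartheta\mu_k^+$ for some $\vartheta<1$ independent of $k$.

Suppose first that $\mu_k\le1$ for infinitely many $k$. Let $a$ be the one of $s_k,Ls_k$ with slope $\mu_k^-$, and $b$ the other. We obtain pairs $(a,b)$, with both entries arbitrarily large, such that
\begin{equation}\label{ab}
\phi(a)\le a,\qquad \frac{\phi(a)}a\le\vartheta\,\frac{\phi(a)+\phi(b)}{a+b}.
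\end{equation}
Fix $\theta\in(\vartheta,1)$. Given $z=[u,w]\in C_c(Q;\R^2)$, consider the staircase with $n=1$ and constant $(a_1,b_1)=(a,b)$ as in \eqref{ab}. Since $w$ is bounded and $\phi$ is not, we can take the pair so large that
\[
\frac{\phi(a)\pm\phi(w)}{a\pm w}\le\min\Big\{2,\frac\theta\vartheta\Big\}\,\frac{\phi(a)}a\qquad\text{in }\overline Q .
\]
Let $d=|u-w|$. Where $u\ge w$, the atoms of $\nu_y$ are $[w,w]$, $[a,a]$ and $[a,-b]$, and
\[
q_1=\frac d{a-w},\qquad p_1=q_1\,\frac{\phi(a)-\phi(w)}{\phi(a)+\phi(b)} .
\]
Integrating in the variable $[\xi,\zeta]$, we find
\begin{align*}
\int|\xi-\zeta|\,d\nu_y&=p_1(a+b)\le\theta d,\\
\int|\xi-u|\,d\nu_y&=(1-q_1)d+q_1(a-u)\le2d,\\
\int|\phi(\zeta)-\phi(w)|\,d\nu_y&\le2q_1\big(\phi(a)-\phi(w)\big)\le4d .
\end{align*}
By symmetry the same bounds hold where $u<w$. Put $E(z):=\sup_t\|u(t)-w(t)\|_1$. For each $\eps>0$, Proposition \ref{real} gives $W\in C_c^\infty(Q)$ with
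\begin{equation}\label{step}
|W|\le\eps,\qquad E(z+DW)\le\theta E(z)+\eps,\qquad \sup_t\|DW(t)\|_1\le6E(z)+\eps .
\end{equation}

Take $\Psi\in C_c^\infty(Q)$ with $\max|\Psi|=2$. Let $z_0=D\Psi$ and $z_{k+1}=z_k+DW_k$, where $W_k$ is given by \eqref{step} for $z=z_k$ and $\eps=2^{-k-1}$. Then $\sum_kE(z_k)<\infty$. So the $z_k$, extended by zero, converge in $L^1(M)$, uniformly in time, to a pair $(u,v)$. This pair is continuous in time with values in $L^1(M)$, is supported in $\overline Q$, and satisfies $u_t=\Delta v$. Since $E(z_k)\to0$, passing to an a.e.\ convergent subsequence gives $v=\phi(u)$.

Finally, $(u,v)=DW$ in distributions, where $W=\Psi+\sum_kW_k$ is compactly supported and $\max|W|\ge1$. Thus $v=W_t$ is not identically zero, and neither is $u$.

It remains to treat the case in which $\mu_k>1$ for all large $k$. Let $a$ be the one of $\phi(s_k),\phi(Ls_k)$ corresponding to the slope $\mu_k^+$, and $b$ the other. Then \eqref{ab} holds for $\phi^{-1}$, because $1/\mu_k^+\le\vartheta/\mu_k\le1$. We run the same argument with $\phi^{-1}$ and $\widetilde D$ in place of $\phi$ and $D$. It gives a nontrivial pair $(v,u)=\widetilde DW$ with $u=\phi^{-1}(v)$, as required.
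\end{proof}

\begin{proof}[Proof of Theorem \ref{pow}]
Let $X=C([t_1,t_2];L^r(B)\times L^{r/m}(B))$. For $z=(u,v)\in X$ set
\[
\|z\|=\sup_t\big(\|u(t)\|_r+\|v(t)\|_{r/m}\big),\qquad E(z)=\sup_t\|u(t)-\phi^{-1}(v(t))\|_r .
\]
The Mazur map $\phi:L^r\to L^{r/m}$ and its inverse are uniformly continuous on bounded sets. Hence so is $E$. Let $Y$ be the closure in $X$ of $\{DW:W\in C_c^\infty(Q)\}$, and put
\[
\mathcal A=(\bar u,\phi(\bar u))+Y,\qquad \mathcal S=\{z\in\mathcal A:E(z)=0\}.
\]
Then $\mathcal S$ is a complete metric space containing $(\bar u,\phi(\bar u))$. Elements of $Y$ vanish at $t_1$ and $t_2$, and their extensions by zero solve $u_t=\Delta v$ in $M\times\R$. So the first component of any $z\in\mathcal S$, extended by $\bar u$ outside $Q$, is a solution to \eqref{cp}.

\smallskip\noindent\emph{Step 1: one correction.} Let $\omega(s)=s^{1/r}+s^{m/r}$. We claim that for every $R$ there is $C_R$ with the following property. If $z\in\mathcal A$, $\|z\|<R$ and $\eps>0$, then some $W\in C_c^\infty(Q)$ satisfies
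\begin{equation}\label{corr}
|W|\le\eps,\qquad E(z+DW)\le\eps,\qquad\|DW\|\le\omega\big(C_RE(z)+\eps\big).
\end{equation}

Choose $\lambda>0$ with $r<\frac1{1+\lambda}+\frac{m\lambda^m}{1+\lambda^m}$, and for $\kappa\ge1$ let
\[
\gamma=\frac{1+\lambda}{\kappa+\lambda}\cdot\frac{\kappa^m+\lambda^m}{\kappa^m(1+\lambda^m)} .
\]
At $\kappa=1$ the function $\log(\gamma\kappa^r)$ vanishes and has derivative $r-\frac1{1+\lambda}-\frac{m\lambda^m}{1+\lambda^m}<0$. We can thus fix $\kappa>1$ with $\gamma\kappa^r<1$.

We first prove \eqref{corr} for any continuous $z=[u,w]$, not necessarily in $\mathcal A$, such that $\|z\|<R$ and $u-w\in C_c(Q)$. Put $d=|u-w|$ and $\ell=1+|u|+|w|$, and use the staircase with
\[
a_j=2\max\{1,\lambda^{-1}\}\,\kappa^{j-1}\ell,\qquad b_j=\lambda a_j\qquad(1\le j\le n).
\]
Then $p_1\le q_1\le d/\ell$, and $p_j=\gamma p_{j-1}$ for $j\ge2$. With constants independent of $n$, this gives
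\begin{equation}\label{e1}
\int|\xi-\zeta|^r\,d\nu_y=p_n(a_n+b_n)^r\le C(\gamma\kappa^r)^n\,d\,\ell^{r-1}.
\end{equation}
Next consider $g=|\xi-u|^r+|\phi(\zeta)-\phi(w)|^{r/m}$. At the atom $[w,w]$ we have $g=d^r\le d\,\ell^{r-1}$. Any other atom of index $j$ in \eqref{nu} has mass at most $C\gamma^jd/\ell$, and $g\le C\kappa^{jr}\ell^r$ there. Summing a geometric series, we get
\begin{equation}\label{e2}
\int g\,d\nu_y\le C\,d\,\ell^{r-1}.
\end{equation}
By H\"older's inequality, $\int_Bd\,\ell^{r-1}dx\le C_RE(z)$ at all times. Taking $n$ large, \eqref{corr} follows from \eqref{e1}, \eqref{e2} and Proposition \ref{real}.

For general $z=[u,w]\in\mathcal A$, the function $u-w$ vanishes at $t_1$ and $t_2$. In $C([t_1,t_2];L^r(B))$ we can therefore approximate $u-w$ by functions in $C_c(Q)$, and $w$ by functions in $C(\overline Q)$. This gives pairs $\tilde z\to z$ in $X$ to which the previous case applies, with $\eps/2$ in place of $\eps$. The resulting $DW$ stay bounded in $X$, so $E(z+DW)-E(\tilde z+DW)\to0$. This proves the claim.

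\smallskip\noindent\emph{Step 2: exact solutions.} Let $z\in\mathcal S$ and $\delta\in(0,1)$. We claim that, if $\Psi\in C_c^\infty(Q)$ and $\|D\Psi\|$ is small enough, then $z+D\Psi$ is a limit in $\mathcal D'(Q)$ of elements of $\mathcal S$ lying within distance $\delta$ of $z$.

Let $R=\|z\|+2$ and $z_0=z+D\Psi$. For small $\|D\Psi\|$ we have $\|D\Psi\|+\omega(C_RE(z_0))<\delta$. Define $z_{k+1}=z_k+DW_k$ by \eqref{corr}, with $2^{-k}\eps$ in place of $\eps$. If $\eps$ is small, then
\[
\|D\Psi\|+\omega\big(C_RE(z_0)+\eps\big)+\sum_{k\ge1}\omega\big((2C_R+1)2^{-k}\eps\big)<\delta .
\]
By induction $\|z_k\|<R$ for all $k$, and $z_k$ converges to some $z^\eps\in\mathcal S$ with $\|z^\eps-z\|<\delta$. Moreover $z^\eps-z_0=D(\sum_kW_k)$ and $|\sum_kW_k|\le2\eps$. Hence $z^\eps\to z_0$ in $\mathcal D'(Q)$ as $\eps\to0$, which is the claim. In particular, $\mathcal S$ has no isolated points.

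\smallskip\noindent\emph{Step 3: Baire category.} For a coordinate box $Q'\subset Q$, $s>r$ and $K\in\mathbb N$, let
\[
\mathcal F^\pm=\{(u,v)\in\mathcal S:\|u_\pm\|_{L^s(Q')}\le K\}.
\]
The quantity $\|u_\pm\|_{L^s(Q')}$ is the supremum of $\pm\iint u\eta$ over nonnegative test functions $\eta$ with $\|\eta\|_{s/(s-1)}\le1$. It is thus lower semicontinuous under distributional convergence, and $\mathcal F^\pm$ is closed. Suppose it has an interior point $(u,v)$. By Step 2,
\begin{equation}\label{contra}
\|(u+\Delta\Psi)_\pm\|_{L^s(Q')}\le K\qquad\text{for all }\Psi\in C_c^\infty(Q)\text{ with }\|D\Psi\|\text{ small.}
\end{equation}

Take a box $Q''\Subset Q'$, a function $\chi\in C_c^\infty(Q')$ equal to $1$ on $Q''$, and $\psi\in C_c^\infty(\R)$ with $\psi''=1$ on $[0,1]$. Cut $Q''$ into slabs of equal width $\rho$ in the first coordinate $x_1$. On one of them, say $P=Q''\cap\{c\le x_1<c+\rho\}$, the mean of $|u|$ is at most its mean on $Q''$. Fix $\beta\in(r,s)$ and let
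\[
\Psi=\pm\rho^{2-1/\beta}\,\chi\,\psi\Big(\frac{x_1-c}\rho\Big).
\]
As $\rho\to0$ we have, uniformly,
\[
\Psi_t=o(1),\qquad \Delta\Psi=\pm\rho^{-1/\beta}\chi\,|\nabla x_1|^2\,\psi''\Big(\frac{x_1-c}\rho\Big)+o(1).
\]
Since $\beta>r$, it follows that $\|D\Psi\|\to0$. On the other hand, for small $\rho$ the mean of $\pm(u+\Delta\Psi)$ on $P$ is at least $c_1\rho^{-1/\beta}$, and $P$ has measure at least $c_1\rho$, with $c_1>0$. Since $\beta<s$, this contradicts \eqref{contra}.

So each $\mathcal F^\pm$ is nowhere dense in $\mathcal S$, and so is each point. Countably many sets $\mathcal F^\pm$ cover all elements of $\mathcal S$ that violate (ii). By Baire's theorem, the ball of radius $\delta$ about $(\bar u,\phi(\bar u))$ contains uncountably many elements that satisfy (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
For $u_0\in L^1(\R^N)$ let $\bar u\in C([0,\infty);L^1(\R^N))$ be the semigroup solution \cite{V}. If $m<1$, apply Theorem \ref{pow} with $r=1$. If $m>1$, the smoothing effect $\|\bar u(t)\|_\infty\le Ct^{-N/(N(m-1)+2)}$ shows that $\phi(\bar u)$ is integrable up to $t=0$ and that $\bar u\in C((0,\infty);L^m)$, so we can take $r=m$. If $m<1$ and $u_0\in L^1_{\rm loc}$, take $r=1$ and the solution in $C([0,\infty);L^1_{\rm loc})$ given by \cite[Theorem 2.1]{HP}.
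\end{proof}

\begin{proof}[Proof of Theorem \ref{uni} and of $(a)\Rightarrow(b)$ in Theorem \ref{char}]
Let $u_1,u_2$ be solutions with the same datum. In both situations $u_i\,\phi(u_i)$ is locally integrable, so \eqref{K} holds. We now follow \cite{GIM}. Fix $S\in(0,T)$, let $\hat e(t)=e^{-t}/(1-e^{-S})$, and set
\[
V=\int_0^S|\phi(u_1)-\phi(u_2)|\,\hat e\,dt,\qquad F=\int_0^S|u_1-u_2|\,\hat e\,dt .
\]
Multiply \eqref{K} by $\hat e$ and by cut-offs approximating the indicator of $(0,S)$. The term at $t=0$ vanishes and the term at $t=S$ has a favourable sign. Hence $\Delta V\ge F$ in $\mathcal D'(M)$. Since $\phi$ is odd, and concave on $(0,+\infty)$, we have $|\phi(a)-\phi(b)|\le2\phi(|a-b|)$ for all $a,b\in\R$. Jensen's inequality then gives
\[
V\le2\phi(F).
\]

In the setting of Theorem \ref{uni}, this shows that $V\in L^{1/m}_{\rm loc}$ and $\Delta V\ge(V/2)^{1/m}$. By \cite[Lemma 2]{B}, if $p>1$ then any $f\in L^p_{\rm loc}(\R^N)$ with $\Delta f\ge|f|^{p-1}f$ in $\mathcal D'(\R^N)$ is nonpositive. Applying this to a multiple of $V$ gives $V=0$.

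Under assumption $(a)$, the function $V$ is bounded and $\Delta V\ge\tilde\phi^{-1}(V)$, where $\tilde\phi(s)=2\phi(s)+s$ belongs to $\mathfrak C$. On a stochastically complete manifold, every nonnegative bounded distributional subsolution of this equation vanishes. This is \cite[Theorem 1.2]{GIM}, combined with the construction in \cite[Section 4]{GIM} of a bounded solution above any such subsolution. So again $V=0$.

In both cases $u_1=u_2$, because $\phi$ is injective and $S$ is arbitrary.
\end{proof}

\begin{proof}[Proof of $(b)\Rightarrow(c)\Rightarrow(a)$]
The first implication is trivial. If $\phi$ is unbounded, $(c)$ fails by Theorem \ref{gen}. If $M$ is stochastically incomplete, \cite[Theorem 1.1]{GIM} gives a nontrivial, nonnegative, bounded distributional solution with datum $0$. For each test function $\eta$ it satisfies $\int u(t)\eta\,dx=\int_0^t\int\phi(u)\Delta\eta\,dx\,ds$ for a.e.\ $t$. Being nonnegative, it tends to $0$ in $L^1_{\rm loc}$ as Definition \ref{ds} requires. So $(c)$ fails in this case too.
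\end{proof}

\appendix

\section{Oscillating potentials}\label{appA}

We first realize a single splitting. Let $e_1,e_2$ be the standard basis of $\R^2$.

\begin{lem}\label{one}
Let $e\in\{\pm e_1,\pm e_2\}$, $z\in C(\overline Q;\R^2)$, $h\in C(\overline Q)$, $\sigma\in C_c(Q;[0,1])$, and let $G:\overline Q\times\R^2\to\R^2$ be continuous. For every $\eps>0$ there is $W\in C_c^\infty(Q)$ such that $|W|\le\eps$ and, for all $t\in[t_1,t_2]$,
\[
\left|\int_BG(y,z+DW)\,dx-\int_B\Big\{\sigma\,G\big(y,z+(1-\sigma)he\big)+(1-\sigma)\,G\big(y,z-\sigma he\big)\Big\}dx\right|\le\eps .
\]
\end{lem}

\begin{proof}
Changing the sign of $h$, we may assume that $e\in\{e_1,e_2\}$. For $\tau\in[0,1)$ let
\[
f_0(y,\tau)=h(y)\big(\mathbf 1_{[0,\sigma(y))}(\tau)-\sigma(y)\big),
\]
extended periodically in $\tau$. The expression in braces equals $\int_0^1G(y,z+f_0e)\,d\tau$. The function $f_0$ is bounded, has zero mean in $\tau$, and has compact support in $y\in Q$. Moreover, $y\mapsto f_0(y,\cdot)\in L^1(0,1)$ is uniformly continuous.

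Mollifying in $(y,\tau)$ gives a smooth $f$ with the same properties and the same bound, and with $\sup_y\|f(y,\cdot)-f_0(y,\cdot)\|_{L^1(0,1)}$ as small as we wish. Since $G$ is uniformly continuous on bounded sets, it is enough to approximate $\int_B\int_0^1g\,d\tau\,dx$, where $g(y,\tau)=G(y,z(y)+f(y,\tau)e)$.

Let $F_1,F_2$ be the periodic functions with zero mean in $\tau$ such that $\partial_\tau F_1=f$ and $\partial_\tau F_2=F_1$. For large $k$ define
\[
W=\frac{F_2(y,kx_1)}{k^2|\nabla x_1|^2}\quad\text{if }e=e_1,\qquad\qquad W=\frac{F_1(y,kx_1+k^3t)}{k^3}\quad\text{if }e=e_2 .
\]
In both cases $W\in C_c^\infty(Q)$, $W\to0$ uniformly, and
\[
DW=f\big(y,kx_1+c(t)\big)\,e+O(1/k),
\]
with $c(t)=0$ or $c(t)=k^3t$. It remains to observe that
\[
\int_Bg(x,t,kx_1+c)\,dx\longrightarrow\int_B\int_0^1g(x,t,\tau)\,d\tau\,dx
\]
uniformly in $t\in[t_1,t_2]$ and $c\in\R$. For $g=g_1(x)g_2(t)e^{2\pi ij\tau}$ this follows from the Riemann--Lebesgue lemma. Linear combinations of such functions are uniformly dense, so it holds for every continuous periodic $g$.
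\end{proof}

The term $kx_1$ in the second phase makes every time slice see both values of the splitting. It is too slow to affect $\Delta W$.

\begin{proof}[Proof of Proposition \ref{real}]
Call a \emph{rule} a triple $(e,h,\sigma)$ as in Lemma \ref{one}, where $h$ and $\sigma$ may now also depend continuously on the state $Z=[\xi,\zeta]\in\R^2$. A rule acts on continuous functions by
\[
(PG)(y,Z)=\sigma\,G\big(y,Z+(1-\sigma)he\big)+(1-\sigma)\,G\big(y,Z-\sigma he\big).
\]
Choose $\chi\in C_c(Q;[0,1])$ equal to $1$ on the support of $u-w$. Choose $\delta>0$ smaller than $a_1-|w|$ and $\phi(a_1)$ on $\overline Q$. For $1\le j\le n$ define the rules
\begin{align*}
H_j:&\quad e=e_1,&h&=\max\{a_j-\zeta,\delta\},&\sigma&=\chi\min\{1,(\xi-\zeta)_+/h\},\\
V_j:&\quad e=-e_2,&h&=\max\{\phi(\xi)+\phi(b_j),\delta\},&\sigma&=\chi\min\{1,(\phi(\xi)-\phi(\zeta))_+/h\}.
\end{align*}
They fix every state with $\xi\le\zeta$, and in particular the graph of $\phi$.

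Suppose that $u>w$ at $y$. Then $H_j$ sends $[a_{j-1},-b_{j-1}]$ to $[a_j,-b_{j-1}]$ with weight $q_j/p_{j-1}$, and to $[-b_{j-1},-b_{j-1}]$ otherwise. Next, $V_j$ sends $[a_j,-b_{j-1}]$ to $[a_j,-b_j]$ with weight $p_j/q_j$, and to $[a_j,a_j]$ otherwise. So $H_1,V_1,\dots,H_n,V_n$, applied in this order, turn $\delta_{z(y)}$ into $\nu_y$.

We follow these $2n$ rules by their reflections through the origin. The reflected rules fix all states with $\xi\ge\zeta$, and they produce $\nu_y$ where $u<w$. If $P_1,\dots,P_{4n}$ are the corresponding operators, then
\[
\int G(y,Z)\,d\nu_y(Z)=(P_1\cdots P_{4n}G)(y,z(y))\qquad\forall y\in\overline Q .
\]

Let $G_i=P_{i+1}\cdots P_{4n}G$, with $G_{4n}=G$, and let $z_0=z$. Given $z_{i-1}$, apply Lemma \ref{one} to $z_{i-1}$ and $G_i$, with the $i$-th rule evaluated at $Z=z_{i-1}(y)$. The factor $\chi$ ensures that $\sigma$ has compact support. We obtain $z_i=z_{i-1}+DW_i$ with $|W_i|\le\eps/(4n)$ and
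\[
\left|\int_BG_i(y,z_i)\,dx-\int_BG_{i-1}(y,z_{i-1})\,dx\right|\le\frac\eps{4n}\qquad\forall t\in[t_1,t_2].
\]
Then $W=\sum_iW_i$ is as required. Lemma \ref{one} also holds for $\widetilde D$, by exchanging the two coordinates of $\R^2$. The same proof therefore gives the last assertion.
\end{proof}

\section{Kato's inequality for distributional solutions}\label{appB}

We need a standard elliptic fact. Suppose that $g\in L^2_{\rm loc}(M)$ and that $\Delta g$ and $g\Delta g$ belong to $L^1_{\rm loc}(M)$. Then $g\in H^1_{\rm loc}(M)$ and
\begin{equation}\label{cacc}
\int|\nabla g|^2\eta^2\le\int|g\Delta g|\,\eta^2+\frac12\int g^2|\Delta(\eta^2)|\qquad\forall\eta\in C_c^\infty(M).
\end{equation}
Indeed, near the support of $\eta$, $g$ is the sum of a harmonic function and the Green potential of an integrable function. So there are smooth $g_j$ with $g_j\to g$ and $\Delta g_j\to\Delta g$ in $L^1$ there. Test $\Delta g_j$ with $\eta^2$ times the truncation of $g_j$ at level $k$, then let $j\to\infty$ and $k\to\infty$. Truncation also shows that $\int\nabla g\cdot\nabla\psi=-\int\psi\Delta g$ for every compactly supported $\psi\in H^1$ with $\psi\Delta g\in L^1$.

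\begin{proof}[Proof of Proposition \ref{kato}]
\emph{Step 1: finite energy.} Let $u$ be either solution and $v=\phi(u)$. We show that $\nabla v\in L^2_{\rm loc}(M\times(0,T))$. By concavity $v^2\le C(|v|+uv)$, so $v$ is locally square integrable.

Fix $\eta\in C_c^\infty(M\times(0,T))$. Choose a time $t_0>0$ before its support, which is a Lebesgue point of $t\mapsto u(t)\in L^1_{\rm loc}$ and at which $u\phi(u)\in L^1_{\rm loc}(M)$. For $t<t_0$ redefine $u=u(t_0)$ and $v=0$. Then $u_t=\Delta v$ in $M\times(-\infty,T)$. With $I=u\phi(u)$, monotonicity of $\phi$ gives
\begin{equation}\label{young}
|u(x,s)\,v(x,s')|\le I(x,s)+I(x,s').
\end{equation}
For $h\in(0,1)$ consider the exponential average $f_h(t)=\frac1h\int_{-\infty}^te^{(s-t)/h}f(s)\,ds$. It satisfies $h\,\partial_tf_h=f-f_h$, whence
\[
h\,\Delta v_h=u-u_h .
\]
By \eqref{young}, $|v_h(u-u_h)|\le I+3I_h$. So \eqref{cacc} shows that $h|\nabla v_h|^2$ is bounded in $L^1_{\rm loc}$, uniformly in $h$. Next we claim that
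\begin{equation}\label{id}
\iint v\,\Delta v_h\,\eta^2=-\iint|\nabla v_h|^2\eta^2+h\iint|\nabla v_h|^2\eta\eta_t-2\iint v\,\eta\,\nabla v_h\cdot\nabla\eta .
\end{equation}
If $u$ and $v$ are first mollified in time, then $v=v_h+h\,\partial_tv_h$ takes values in $H^1_{\rm loc}$, and \eqref{id} follows by integration by parts. When the mollification is removed, the right-hand side converges because $v,\nabla v_h\in L^2_{\rm loc}$. The left-hand side converges by Vitali's theorem, since by \eqref{young} the product $|v(u-u_h)|$ of the mollified functions is dominated by the mollification of $3I+I_h$.

Let $\Phi(s)=\int_0^s\phi$. On the support of $\eta$, convexity and Jensen's inequality give
\[
h\,v\,\Delta v_h=\phi(u)(u-u_h)\ge\Phi(u)-\Phi(u_h)\ge\Phi(u)-\Phi(u)_h=h\,\partial_t\Phi(u)_h .
\]
As $0\le\Phi(u)\le I$, the left-hand side of \eqref{id} is bounded below uniformly in $h$. By Young's inequality, $\iint|\nabla v_h|^2\eta^2$ is then bounded uniformly in $h$. Letting $h\to0$ completes the step.

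\smallskip\noindent\emph{Step 2: doubling of the time variable.} This is Otto's argument \cite{O}, in local form. Write $v_i=\phi(u_i)$. Let $S(\tau)=\max\{-1,\min\{1,\tau/\eps\}\}$ and
\[
J(a,b)=\int_b^aS\big(\phi(\tau)-\phi(b)\big)\,d\tau .
\]
Then $J$ is convex in $a$, $0\le J\le|a-b|$, and $J\to|a-b|$ as $\eps\to0$. For a.e.\ $s$ and $t>h$,
\[
J\big(u_1(t),u_2(s)\big)-J\big(u_1(t-h),u_2(s)\big)\le S\big(v_1(t)-v_2(s)\big)\,\Delta\!\int_{t-h}^tv_1\,d\tau .
\]
Multiply by $\psi/h$, where $0\le\psi\in C_c^\infty(M\times(0,T)^2)$, integrate, and let $h\to0$. With $w=v_1(t)-v_2(s)$, Step 1 gives
\[
-\iiint J\big(u_1(t),u_2(s)\big)\,\psi_t\le-\iiint\nabla v_1(t)\cdot\nabla\big(S(w)\psi\big).
\]
Add the same inequality with the roles of $(u_1,t)$ and $(u_2,s)$ exchanged. Since $S$ is odd, the right-hand sides sum to
\[
-\iiint\nabla w\cdot\nabla\big(S(w)\psi\big)\le-\iiint S(w)\,\nabla w\cdot\nabla\psi .
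\]
Letting $\eps\to0$, we obtain
\[
-\iiint|u_1(t)-u_2(s)|\,(\psi_t+\psi_s)\le\iiint|v_1(t)-v_2(s)|\,\Delta\psi .
\]
Finally take $\psi=\eta\big(x,\frac{t+s}2\big)\varrho(t-s)$, with $\eta\ge0$ a test function, and let the mollifier $\varrho$ tend to the Dirac mass. This gives \eqref{K}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 1--50.

\bibitem{BF} M. Bonforte, A. Figalli, \emph{The Cauchy--Dirichlet problem for the fast diffusion equation on bounded domains}, arXiv:2308.08394.

\bibitem{B} H. Brezis, \emph{Semilinear equations in $\R^N$ without condition at infinity}, Appl. Math. Optim. 12 (1984), 271--282.

\bibitem{BC} H. Brezis, M.G. Crandall, \emph{Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$}, J. Math. Pures Appl. 58 (1979), 153--163.

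\bibitem{CT} M. Colombo, R. Tione, \emph{Non-classical solutions of the $p$-Laplace equation}, arXiv:2201.07484.

\bibitem{DK} B.E.J. Dahlberg, C.E. Kenig, \emph{Weak solutions of the porous medium equation}, Trans. Amer. Math. Soc. 336 (1993), 711--725.

\bibitem{DaK} P. Daskalopoulos, C.E. Kenig, \emph{Degenerate Diffusions}, EMS Tracts in Mathematics 1, 2007.

\bibitem{F} D. Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 889--909.

\bibitem{GIM} G. Grillo, K. Ishige, M. Muratori, \emph{Nonlinear characterizations of stochastic completeness}, J. Math. Pures Appl. 139 (2020), 63--82.

\bibitem{GIMP} G. Grillo, K. Ishige, M. Muratori, F. Punzo, \emph{A general nonlinear characterization of stochastic incompleteness}, arXiv preprint, 2023.

\bibitem{GMP} G. Grillo, M. Muratori, F. Punzo, \emph{Fast diffusion on noncompact manifolds: well-posedness theory and connections with semilinear elliptic equations}, Trans. Amer. Math. Soc. 374 (2021), 6367--6396.

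\bibitem{HP} M.A. Herrero, M. Pierre, \emph{The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985), 145--158.

\bibitem{KMSX} B. Kleiner, S. M\"uller, L. Sz\'ekelyhidi Jr., X. Xie, \emph{Rigidity of Euclidean product structure: breakdown for low Sobolev exponents}, Commun. Pure Appl. Anal. 23 (2024).

\bibitem{MRS} S. M\"uller, M.O. Rieger, V. \v Sver\'ak, \emph{Parabolic systems with nowhere smooth solutions}, Arch. Ration. Mech. Anal. 177 (2005), 1--20.

\bibitem{O} F. Otto, \emph{$L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations}, J. Differential Equations 131 (1996), 20--38.

\bibitem{PS} M. Pierre, D. Schmitt, \emph{Blowup in reaction-diffusion systems with dissipation of mass}, SIAM J. Math. Anal. 28 (1997), 259--269.

\bibitem{V} J.L. V\'azquez, \emph{The Porous Medium Equation. Mathematical Theory}, Oxford University Press, 2007.

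\end{thebibliography}

\end{document}
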